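\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hG}{\widehat{G}}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Fully Dynamic Schur Complements and Random Walks\\ on Directed Eulerian Graphs in Subpolynomial Time}
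\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spectral sparsifiers of directed graphs can be maintained under edge updates in polylogarithmic time. However, reading a random-walk quantity off a sparsifier still takes time at least linear in the number of vertices. We remove this cost.

We give a fully dynamic data structure for directed Eulerian graphs with polynomially bounded weights. Given any set $Q$ of vertices, it returns a $(1\pm\eps)$-spectral approximation of the Schur complement onto $Q$. Updates take $n^{o(1)}$ expected amortized time and queries take $|Q|\cdot n^{o(1)}$ expected time, against an oblivious adversary. No expansion or mixing assumption is made. As a consequence we maintain $(1\pm\eps)$-approximate commute times and escape probabilities in subpolynomial time per operation. We also obtain additive approximations of hitting times, personalized PageRank, and entries of the inverse of a row and column diagonally dominant M-matrix. To our knowledge, no sublinear bound was known for these problems on general Eulerian graphs.

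The main ingredient is a directed vertex sparsifier that preserves degree balance exactly and whose recourse is far smaller than the factor by which it shrinks the graph.
\end{abstract}

\section{Introduction}

Fast algorithms for random walks on directed graphs rest on linear algebra in \emph{Eulerian} graphs, where every vertex has equal weighted in-degree and out-degree \cite{CKP16,CKP17,CKK18}. Zhao \cite{Zha25} showed that the spectral sparsifiers behind these algorithms can be maintained under edge insertions and deletions. He proposed them as a basis for dynamic algorithms for hitting times, escape probabilities, PageRank and related quantities.

An edge sparsifier does not achieve this by itself. It has as many vertices as the input, so a query answered by a static solver costs $\Omega(n)$ time, and on a sparse graph nothing is gained. One has to remove vertices as well. We use the following notion of approximation, which agrees with those of \cite{CKP17,Zha25} up to a constant factor in $\eps$.

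\begin{definition}[Eulerian spectral approximation]
For a weighted directed graph $G=(V,E,w)$ and $x,y\in\R^V$, let
\[
\cL_G(x,y)=\sum_{e=(u,v)}w_e\,x_u(y_u-y_v),\qquad \cE_G(x)=\frac12\sum_{e=(u,v)}w_e(x_u-x_v)^2 .
\]
For Eulerian graphs $G$ and $H$, we write $H\approx_\eps G$ if for all $x,y$,
\[
|\cL_H(x,y)-\cL_G(x,y)|\le\eps\sqrt{\cE_G(x)\,\cE_G(y)} .
\]
\end{definition}

\begin{definition}[Schur complement]
For a set $T$ of \emph{terminals}, $\Sc(G,T)$ is the graph on $T$ in which the edge $(a,b)$ has weight $\deg(a)$ times the probability that the random walk from $a$ first returns to $T$ at $b$.
\end{definition}

The Schur complement records how the walk moves between terminals. For two terminals it already determines their commute time. We ask whether Schur complements of a changing Eulerian graph can be approximated in time essentially independent of the size of the graph, and we show that they can.

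\subsection{Our results}

The input is a directed graph on $n$ vertices with integer weights at most $\poly(n)$. It undergoes arbitrary edge insertions and deletions, and may be queried whenever it is Eulerian. Updates and queries are chosen by an oblivious adversary. In this subsection $\eps\ge1/\polylog n$.

\begin{theorem}[Dynamic directed Schur complement]\label{thm:main}
There is a data structure with preprocessing time $(m+n)\,n^{o(1)}$ and expected amortized update time $n^{o(1)}$ that supports the following query. Given a vertex set $Q$, it returns in expected time $|Q|\,n^{o(1)}$ an Eulerian graph $H$ containing $Q$ such that, with high probability, $\Sc(H,Q)\approx_\eps\Sc(G,Q)$.
\end{theorem}

The overhead is $2^{O(\log^{0.9}n)}$; see Theorem~\ref{thm:formal}. As in \cite{Zha25}, the returned graph may have extra vertices.

\begin{corollary}[Random-walk quantities]\label{cor:walk}
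With the same update time, and in expected time $n^{o(1)}$ per query, we can compute the following for vertices $u,v$ of a strongly connected Eulerian graph, with high probability.
\begin{enumerate}[nosep]
\item The commute time between $u$ and $v$, and the probability that the walk from $u$ reaches $v$ before returning to $u$, both within a factor $1\pm\eps$.
\item The hitting time from $u$ to $v$ within $\pm\eps\tau$, where $\tau$ is any given upper bound on the maximum hitting time.
\item The personalized PageRank $p_u(v)$ within $\pm\eps\sqrt{p_u(u)\,p_v(v)\deg(v)/\deg(u)}$, for a fixed rational restart probability with polynomially bounded denominator.
\end{enumerate}
\end{corollary}

A matrix is \emph{RCDD} if its off-diagonal entries are nonpositive and its row and column sums are nonnegative.

\begin{corollary}[RCDD systems]\label{cor:rcdd}
Let $M$ be an invertible RCDD matrix with polynomially bounded integer entries, undergoing entry updates. With the same update time, given vectors $x,y$ with $s$ nonzeros, we can compute $x^\top M^{-1}y$ within $\pm\eps\sqrt{x^\top M^{-1}x\cdot y^\top M^{-1}y}$, with high probability, in expected time $s\,n^{o(1)}$.
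\end{corollary}

The Eulerian assumption cannot simply be dropped. In a general directed graph, a multiplicative approximation of the escape probability decides reachability. Dynamic reachability requires polynomial time per operation under the OMv conjecture \cite{HKNS15}. We do not obtain worst-case update time, robustness against an adaptive adversary, or polynomially small $\eps$.

\subsection{Overview}

\paragraph{The recourse barrier.}
A vertex sparsifier approximates $\Sc(G,T)$ for a set $T$ that is $k$ times smaller than $G$ and contains the endpoints of all recent updates. In \cite{DGGP19} it is built from random walks between terminals. A new terminal cuts $\poly(k)$ walks, so the sparsifier changes in $\poly(k)$ edges. To recurse down to constant size we need recourse $k^{o(1)}$. Directed graphs add a second difficulty. Degree balance must hold exactly, and it must be restored locally, because a tiny circulation around a long cycle can dominate the behavior of the walk.

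\paragraph{One family of walks for all terminal sets.}
In Section~\ref{sec:walks} we decompose the edge weights exactly into short walks. Cutting these walks at the terminals then gives a balanced graph. We build the walks by joining shorter ones through sparse couplings that are spectrally close to the product coupling. As a result, one family approximates $\Sc(G,T)$ for \emph{all} admissible $T$ at once, so terminals may be chosen after looking at the walks. Heavy clusters that would trap a walk are split off as closed walks. The price is that each terminal brings $O(\log n)$ others with it.

\paragraph{Absorbing light changes.}
Section~\ref{sec:reduce} reduces the recourse. We group the walks into expanding pieces so that each vertex, terminal or not, meets few pieces. Each piece is sampled and then balanced by a star, as in \cite{Zha25}. The walks cut by a new terminal may end at many old terminals, but they carry little weight at most of them. We move such ends to the center of the star. This causes a small error and does not change the star's weights. The cut walks then have few distinct ends and can be sparsified again.

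\paragraph{Hubs.}
This argument fails at a vertex that carries most of the walks of many terminals. We protect against such hubs with extra random terminals. They are drawn from a distribution found by multiplicative weights, under which every vertex is cheap in expectation.

\paragraph{From batches to updates.}
The construction loses a factor with every round of changes, so it only handles $\log^{0.1}n$ batches. In Section~\ref{sec:dynamic} we stack the vertex sparsifiers in this batch model and convert to single updates once, at the top.

\subsection{Related works}

\paragraph{Dynamic edge sparsifiers.}
Fully dynamic spectral sparsifiers were introduced in \cite{ADKKP16} and extended to directed graphs in \cite{Zha25}. Adaptive adversaries are treated in \cite{BBG22,ASR26}. These algorithms keep all vertices.

\paragraph{Dynamic vertex sparsifiers and random walks.}
For undirected graphs, Durfee, Gao, Goranci and Peng \cite{DGGP19} gave the first sublinear algorithm for fully dynamic effective resistances in general graphs. Chen, Goranci, Henzinger, Peng and Saranurak \cite{CGH20} obtained $n^{2/3+o(1)}$ time, and \cite{GLP21,BGJ22} developed the technique for maximum flow. Partially dynamic graphs are studied in \cite{GKP26}. The published fully dynamic bounds that we know for general graphs are polynomial even in this special case of Theorem~\ref{thm:main}. For directed graphs, the closest work is that of Peng, Sachdeva, Yang and Zhao \cite{PSYZ26}. They maintain random-walk quantities on undirected expanders and on $\kappa$-uniform directed graphs, which mix rapidly and satisfy a condition on the stationary distribution. That class is incomparable with the Eulerian graphs, which may mix slowly.

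\paragraph{Techniques.}
Our couplings randomize the interval patching of \cite{CKP17,Zha25}, and they play the role of the expander in derandomized squaring \cite{RV05}. The elimination schedule follows \cite{KLP16,PS22}. The potential in Lemma~\ref{lem:cluster} comes from the cut-matching game of \cite{KKOV07}. Finding a distribution over structures by multiplicative weights is in the spirit of \cite{Rac08}. The conversion from batches to updates is that of \cite{NSW17,JS21}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs.}
Graphs are directed and weighted unless stated otherwise. They may have loops and parallel edges, and $|G|$ is the number of edges. Isolated vertices are added or dropped freely. If $G$ is Eulerian then $\cL_G(x,x)=\cE_G(x)$. For a walk $\sigma$, $\osc_y(\sigma)$ is the largest difference between two values of $y$ on its vertices.

\paragraph{Schur complements.}
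Let $G$ be Eulerian. Then so is $\Sc(G,T)$, and $\Sc(\Sc(G,T),Q)=\Sc(G,Q)$ for $Q\subseteq T$. Call $y$ \emph{harmonic} outside $T$ if $\cL_G(z,y)=0$ for all $z$ that vanish on $T$. Call it \emph{coharmonic} if $\cL_G(y,z)=0$ for all such $z$. Every function on $T$ has a harmonic and a coharmonic extension; we take them to be zero on components that miss $T$. If $y$ is harmonic or $x$ is coharmonic, then
\begin{equation}\label{eq:harm}
\cL_G(x,y)=\cL_{\Sc(G,T)}(x|_T,y|_T).
\end{equation}
In particular, both extensions of $x\in\R^T$ have energy $\cE_{\Sc(G,T)}(x)$. A chain of $j$ successive $\eps$-approximations is an $O(j\eps)$-approximation if $j\eps\le1$. The next lemma is standard; a proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:schur}
If $H\approx_\eps G$ and $\eps\le1/4$, then $\Sc(H,T)\approx_{2\eps}\Sc(G,T)$ for every $T$.
\end{lemma}

\paragraph{Parameters.}
Throughout, $n$ is the number of vertices of the original input and is assumed large. Logarithms are base two, and $\eps\ge2^{-O(\log^{0.1}n)}$. We set
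\[
\ell=\lceil\log^{0.1}n\rceil+1,\qquad k=2^{\lceil\log^{0.4}n\rceil},\qquad K=2^{\lceil\log^{0.6}n\rceil},\qquad \eps_0=\eps/\log n .
\]
The symbol $\Gamma$ stands for any quantity bounded by $2^{O(\ell)}$, such as $\polylog n$ or $1/\eps_0$.

All graphs have $\poly(n)$ edges. Their weights are at most $2^{O(\log^2n)}$ and are multiples of a \emph{unit}, a power of two that is at least $2^{-O(\log^2n)}$. This is preserved because each reduction below changes the unit and the total weight by $\poly(n)$ factors, and we nest fewer than $\log n$ reductions.

High probability means $1-n^{-C}$ for an arbitrarily large constant $C$, also on small subproblems. We condition on all such events. A polynomial cap on the running time makes their failure irrelevant to expected times.

\paragraph{Static tools.}
We use the scalar and matrix Bernstein inequalities \cite{Tro12} and the following two results.

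\begin{proposition}[\cite{CKP16,CKK18}]\label{prop:solve}
A linear system in an invertible RCDD matrix with $m$ nonzeros and condition number $\kappa$ can be solved to relative error $\delta$ in time $m\cdot\polylog(n\kappa/\delta)$, with high probability.
\end{proposition}

For our graphs this computes harmonic extensions to precision $2^{-O(\log^2n)}$ in time $m\cdot\polylog n$.

An undirected unweighted multigraph is a \emph{$(\phi,\Delta)$-expander} if its degrees are at most $\Delta/2$ and every set $U$ of at most half the vertices has at least $\phi\Delta|U|$ outgoing edges. Padding all degrees to $\Delta$ with loops gives the following forms of expander decomposition, expander pruning \cite{SW19}, and Cheeger's inequality.

\begin{proposition}\label{prop:exp}\
\begin{enumerate}[label=(\alph*),nosep]
\item Given a multigraph with $r$ vertices and degrees at most $\Delta/2$, we can partition its vertices into induced $(\phi,\Delta)$-expanders with $\phi\Delta r\cdot\polylog n$ edges between them. This takes time $\Delta r\phi^{-1}\polylog n$ and succeeds with high probability.
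\item After $i$ edges are deleted from a $(\phi,\Delta)$-expander, we can find $O(i/(\phi\Delta))$ vertices whose removal leaves an $(\Omega(\phi),\Delta)$-expander. This takes time $i\cdot\poly(\Delta,\phi^{-1},\log n)$.
\item In a $(\phi,\Delta)$-expander, $\sum_{\{s,s'\}}(y_s-y_{s'})^2\ge\frac12\phi^2\Delta\sum_s(y_s-\bar y)^2$. Here the first sum is over edges and $\bar y$ is the mean of $y$.
\end{enumerate}
\end{proposition}

\section{A walk decomposition for all terminal sets}\label{sec:walks}

Let $G$ be Eulerian with $m\ge k$ edges and no isolated vertices. Its \emph{elements} are its vertices and edges. We will assign to each element $z$ a set $\cl(z)\ni z$, such that $z'\in\cl(z)$ implies $\cl(z')\subseteq\cl(z)$. The closure of an edge contains its endpoints. A set $A$ of \emph{active} elements is \emph{closed} if it contains the closure of each member. The active vertices are the terminals, denoted $T$.

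A \emph{modification} of $G$ at $A$ is an Eulerian graph $G'$ obtained by deleting active edges and inserting edges between terminals. New vertices may be added, and they count as terminals.

Given a weighted family of walks, cut each walk that starts in $T$ at all its visits to $T$. Discard the parts that consist of an active edge. The remaining parts are the \emph{segments}, and each has the weight of its walk. Let $H(A)$ be the graph on $T$ that has one edge for each segment, from its first vertex to its last, together with the active and inserted edges of $G'$.

\begin{theorem}\label{thm:walks}
In time $\poly(K)\,m$ we can compute a family of walks, a closure operator and a closed set $A_0$ such that the following hold with high probability.
\begin{enumerate}[label=(W\arabic*),nosep]
\item Each walk has length at most $K$, and the total length is at most $Km/k$. Each element outside $A_0$ occurs at most $K$ times. Also $|\cl(z)|=O(\log n)$ and $|A_0|=O(m\log n/k)$.
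\item Each walk either has both ends in $A_0$, or is a closed walk whose first vertex lies in the closure of each of its elements.
\item For every closed $A\supseteq A_0$ and every modification $G'$ at $A$, the graph $H(A)$ is Eulerian and $H(A)\approx_{\eps_0}\Sc(G',T)$.
\item For every such $A$ and $G'$, every $x\in\R^T$ has an extension $y$ to all vertices with
$\sum_{\text{segments }\sigma}w_\sigma\osc_y(\sigma)^2\le\polylog n\cdot\cE_{H(A)}(x)$.
\end{enumerate}
\end{theorem}

\subsection{The construction}

We maintain a set $C$ of \emph{junctions}, a family of \emph{open} walks with both ends in $C$, and an \emph{archive} of closed walks. Initially $C=V$ and the open walks are the edges. At all times, equal open weight enters and leaves each junction, and the traversals of each edge $e$ have total weight $w_e$. Let $\eta=\log^{-2}n$ and $\mu=\eps_0\log^{-12}n$. Let $s=\Theta(\mu^{-2}\log n)$ be a power of two.

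Suppose no open walk both starts and ends at $v$. Let $p$ range over the open walks ending at $v$ and $q$ over those starting at $v$. Each side has the same total weight $\Delta$. A \emph{coupling} is a nonnegative matrix $\pi$ with row sums $w_p$ and column sums $w_q$. \emph{Gluing at $v$} replaces these walks by the concatenations $pq$, with weights $\pi_{pq}$. The product coupling is $\pi^*_{pq}=w_pw_q/\Delta$. Write $\|X\|_w$ for the operator norm of the matrix $(X_{pq}/\sqrt{w_pw_q})$.

\begin{lemma}[Sparse coupling]\label{lem:couple}
Suppose some of these $N$ walks are called inner, and they form at most a $\delta$ fraction of the weight on each side. With high probability we can find a coupling with at most $sN$ nonzeros, all multiples of $1/s$ times the unit, such that $\|\pi-\pi^*\|_w=O(\mu)$. We can also require either one of the following.
\begin{enumerate}[label=(\alph*),nosep]
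\item At most a $\delta+\mu$ fraction of the weight of each walk is coupled with inner walks.
\item If $\delta\le\mu$, no two inner walks are coupled.
\end{enumerate}
\end{lemma}

\begin{proof}
Lay out each side as arcs on a circle of length $\Delta$, with the inner walks consecutive. Rotate one circle by a uniformly random multiple of the unit. The overlap lengths form a coupling with at most $N$ nonzeros and expectation $\pi^*$. Every coupling has $\|\cdot\|_w\le1$ by Cauchy--Schwarz. Averaging $s$ independent copies gives the norm bound and (a), by Bernstein's inequalities. For (b), condition each rotation on the two inner arcs being disjoint. The excluded event has probability at most $2\mu$, so the expectation moves by $O(\mu)$ in norm.
\end{proof}

We run $R=O(\log k)$ rounds. Round $i$ starts with the junction set $C_i$ and has three stages.

\paragraph{Archiving.}
Let $h_a(u)$ be the probability that the random walk in $G$ from $u$ first meets $C_i$ at $a$. We compute a partial map $f_i:V\to C_i$ with
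\[
h_a(u)\ge1-\eta^2\ \Longrightarrow\ f_i(u)=a\ \Longrightarrow\ h_a(u)\ge1-\eta .
\]
To do so, name the junctions by strings of $O(\log n)$ bits. For each position, use Proposition~\ref{prop:solve} to estimate within $\eta^2$ the probability that the first junction met has a one there. Set $f_i(u)=a$ if all estimates are within $2\eta^2$ of the bits of $a$. A union bound over the positions gives the second implication.

Archive every open walk from $a$ to $a$ all of whose vertices are mapped to $a$. Drop the junctions that are left without open walks.

\paragraph{Selecting.}
Choose $F\subseteq C$ with $|F|\ge|C|/32$ such that, at each $v\in F$, at least half of the outgoing non-loop weight goes to $C\setminus F$ and at least half of the incoming non-loop weight comes from $C\setminus F$. To find $F$, sample each junction with probability $1/8$ and discard the violators. By Markov's inequality a sampled junction survives with probability at least $1/2$. Hence $O(\log n)$ attempts suffice.

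\paragraph{Eliminating.}
Call an open walk \emph{inner} if both its ends are in $F$. A \emph{halving step} gives each $v\in F$ a twin $v'$, and splits each walk with an end in $F$ into two copies of half the weight.
\begin{itemize}[nosep]
\item For an inner walk from $u$ to $v$, one copy runs from $u$ to $v'$ and the other from $u'$ to $v$.
\item For a walk with a single end $v$ in $F$, one copy uses $v$ and the other uses $v'$.
\end{itemize}
No walk has two ends at twins, so we can glue at all twins. Inside a glued walk, a visit to $v'$ counts as a visit to $v$.

We repeat halving steps with Lemma~\ref{lem:couple}(a) until inner walks form at most a $\mu$ fraction of the incoming and of the outgoing weight at every $v\in F$. One more halving step with Lemma~\ref{lem:couple}(b) leaves no inner walks. We then glue at every $v\in F$ and remove $F$ from $C$. Each halving step, and this last operation, is called a \emph{gluing step}.

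\medskip
For a vertex $u$, let $\cl(u)$ be the smallest set that contains $u$ and is closed under all the maps $f_i$. For an edge $e=(u,v)$, let $\cl(e)=\{e\}\cup\cl(u)\cup\cl(v)$.

\subsection{Analysis}

Consider a moment after $j\le\log n$ gluing steps. Let $A$ be closed under the maps defined so far, and let $G'$ be a modification at $A$. Define a graph $H$ on $T\cup C$ in the same way as $H(A)$, by cutting all open walks, and the archived walks that start in $T$, at their visits to $T$. The twin of a terminal is identified with that terminal. An archived walk that does not start in $T$ avoids $T$, since $A$ is closed. Hence the discarded traversals of an active edge $e$ weigh exactly $w_e$, and $H$ is Eulerian.

\begin{lemma}\label{lem:inv}
For all such $A$ and $G'$ we have $\Sc(H,T)\approx_{O(j\mu)}\Sc(G',T)$. Moreover, if $y$ is the harmonic extension in $G'$ of some $x\in\R^T$, then $\sum_\sigma w_\sigma\osc_y(\sigma)^2=O((j+1)^2)\,\cE_{G'}(y)$, where the sum is over the segments of $H$.
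\end{lemma}

\begin{proof}
Initially $H=G'$. Archiving only removes loops from $H$, and gluing at a terminal has no effect. The remaining changes decompose into three kinds.

\emph{Twinning.} Each vertex of $F\setminus T$ is doubled, and each copy receives half of every incident edge. The new random walk projects to the old one, so the Schur complement onto $T$ is unchanged.

\emph{Gluing by product couplings.} The non-terminals at which we glue form an independent set of $H$. Product couplings eliminate them exactly, giving a graph $H^*$ with the same Schur complement onto $T$.

\emph{Replacing $\pi^*$ by $\pi$.} Fix a non-terminal $v$ at which we glue, and let $z,z'$ be test vectors. Let $z_p$ be the value of $z$ at the start of the last segment of $p$. Let $z'_q$ be the value of $z'$ at the end of the first segment of $q$. The replacement changes $\cL(z,z')$ by $-\sum_{p,q}(\pi-\pi^*)_{pq}z_pz'_q$. The marginals agree, so we may subtract the weighted means $\bar z$ and $\bar z'$. The change is therefore at most
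\[
O(\mu)\Big(\sum_pw_p(z_p-\bar z)^2\Big)^{1/2}\Big(\sum_qw_q(z'_q-\bar z')^2\Big)^{1/2}.
\]
Each of the two sums is at most twice the energy of its vector on the biclique that eliminating $v$ adds to $H^*$. These bicliques are edge-disjoint. By Cauchy--Schwarz, the new graph is an $O(\mu)$-approximation of $H^*$. With Lemma~\ref{lem:schur} this proves the first claim.

For the second claim, give each twin the value of its original under $y$. We first show that
\begin{equation}\label{eq:energy}
\cE_H(y)\le2\,\cE_{G'}(y)\qquad\text{for every graph $H$ in the above sequence.}
\end{equation}
Let $\rho(H)$ be the least number with $|\cL_H(z,y)|\le\rho(H)\sqrt{\cE_H(z)}$ for all $z$ vanishing on $T$. Write $y=y^0+y^1$, where $y^1$ is the harmonic extension of $x$ in $H$. Then $\cE_H(y^0)=\cL_H(y^0,y)\le\rho(H)\sqrt{\cE_H(y^0)}$, so
\begin{equation}\label{eq:resid}
\sqrt{\cE_H(y)}\le\rho(H)+\sqrt{\cE_{\Sc(H,T)}(x)} .
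\end{equation}
Initially $\rho=0$. Twinning does not increase $\rho$, because averaging $z$ over each pair of twins preserves $\cL(z,y)$ and, by convexity, does not increase the energy. Exact elimination does not increase $\rho$ either: extend $z$ coharmonically and apply \eqref{eq:harm}. Finally, replacing $\pi^*$ by $\pi$ gives $\rho\le(1+O(\mu))\rho(H^*)+O(\mu)\sqrt{\cE_{H^*}(y)}$. By induction, using \eqref{eq:resid} and the first claim, we get $\rho=O(j\mu)\sqrt{\cE_{G'}(y)}$ and \eqref{eq:energy}.

For a segment $\sigma$ from $a$ to $b$, let $\dev(\sigma)=\max_{u\in\sigma}|y_u-y_a|$. Put $\Phi^2=\sum_\sigma w_\sigma\dev(\sigma)^2$. Initially $\Phi^2\le2\cE_{G'}(y)$. When $\sigma$ is glued to a following segment $\sigma'$,
\[
\dev(\sigma\sigma')\le\sqrt{\dev(\sigma)^2+\dev(\sigma')^2}+|y_a-y_b| .
\]
In one gluing step each segment is glued at no more than one end, and couplings preserve weights. By Minkowski's inequality and \eqref{eq:energy}, the step increases $\Phi$ by at most $2\sqrt{\cE_{G'}(y)}$. Since $\osc_y\le2\dev$, the claim follows.
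\end{proof}

\begin{lemma}\label{lem:progress}
Each round has $O(\log\log n)$ gluing steps.
\end{lemma}

\begin{proof}
By induction, fewer than $\log n$ gluing steps precede round $i$. The set $C_i$ is closed at that time, because $f_{i'}$ fixes $C_{i'}\supseteq C_i$ for $i'\le i$. Apply Lemma~\ref{lem:inv} with $A=C_i$, $G'=G$ and $y=h_a$. By \eqref{eq:harm}, $\cE_G(h_a)$ is at most twice the non-loop weight leaving $a$. A loop at $a$ that is not archived contains a vertex with $h_a<1-\eta^2$, so its oscillation exceeds $\eta^2$. These loops therefore weigh at most $O(\log^{10}n)$ times the non-loop weight at $a$.

It follows that the inner fraction $\delta$, on either side of any $v\in F$, starts at most $1-\Omega(\log^{-10}n)$. A new inner walk arises only by gluing two inner walks. So a halving step replaces the bound $\delta$ by $\delta(\delta+\mu)$. While $\delta\ge1/2$, this multiplies $1-\delta$ by at least $5/4$. After one further step $\delta\le0.3$, and from then on $2\delta$ is at least squared in each step until $\delta\le\mu$.
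\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
Choose $R$ so that at most $m/k$ junctions remain. There are $j=O(\log k\log\log n)$ gluing steps in total. Each multiplies the number of walks by at most $2s$, divides the unit by at most $2s$, and at most doubles the length of a walk. Since $(4s)^j\le2^{O(\log^{0.5}n\log\log n)}\le K/k$, the bounds on length and time hold. Let $A_0$ be the closure of the remaining junctions and of the $O(m/k)$ elements that occur more than $K$ times.

It remains to bound $|\cl(u)|$. A member $a\ne u$ is reached from $u$ by a chain of maps, none of which fixes its argument. The rounds along this chain strictly increase, since $f_{i'}$ fixes $C_i$ for $i'\le i$. If the last round is $i$, the strong Markov property shows that the walk from $u$ first meets $C_i$ at $a$ with probability at least $1-R\eta>1/2$. So each round contributes at most one member, and $|\cl(u)|\le R+1$. This proves (W1).

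Property (W2) holds by the archiving rule. When $A\supseteq A_0$, all remaining junctions are terminals and $H=H(A)$. Then (W3) and (W4) follow from Lemma~\ref{lem:inv} and \eqref{eq:harm}.
\end{proof}

\section{A batch-dynamic vertex sparsifier with low recourse}\label{sec:reduce}

A \emph{batch} for an Eulerian graph is a set of edge deletions, edge insertions and marked vertices, after which the graph is again Eulerian. Its size is the number of these entries.

\begin{theorem}\label{thm:reduce}
Given an Eulerian graph $G$ with $m\ge k$ edges, in time $\poly(K)\,m$ we can construct an Eulerian graph $\hG$ with at most $m/\sqrt k$ edges. We can then process $\ell$ batches chosen independently of our random bits. A batch $B$ takes time $\poly(K)|B|$ and produces a batch $\widehat B$ for $\hG$, with the same marks, such that
\[
\E|\widehat B|\le\lambda|B|,\qquad\lambda=2^{O(\ell^3)} .
\]
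With high probability, after each batch the current graph $G'$ satisfies $\Sc(\hG,Q)\approx_{O(\eps_0)}\Sc(G',Q)$ for every set $Q$ of marked vertices.
\end{theorem}

We apply Theorem~\ref{thm:walks} once and maintain a growing closed set $A\supseteq A_0$. A batch activates its marked vertices, the endpoints of its inserted edges, and the edges of $G$ that it deletes. Hence $G'$ is always a modification at $A$. The graph $H(A)$ has the right spectral behavior, but it is too large and changes too quickly. We maintain an approximation of it.

\subsection{Clustering walks}

A \emph{slot} is a set of walk ends that lie at the same vertex. That vertex is the \emph{label} of the slot.

\begin{lemma}\label{lem:cluster}
Let $\cC$ be a set of weighted walks of length $O(K)$. Suppose their ends are partitioned into $r'\le r\cdot\polylog n$ slots, each holding weight at most $d$. Let $M\le\poly(K)$ be a positive integer with $M\ge16|\cC|/r$. There are $t\le\polylog n$ and $\phi\ge1/\polylog n$ such that, in time $\poly(K)\,r$ and with high probability, we can find a partition of the slots into clusters, a set of \emph{accepted} walks, and an undirected multigraph $J$ on the slots, with the following properties.
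\begin{enumerate}[label=(\alph*),nosep]
\item Each accepted walk has both ends in one cluster. Accepted walks of different clusters share no vertex. The other walks weigh at most $rd/2$ in total.
\item Each cluster induces a $(\phi,2tM)$-expander in $J$.
\item Each edge of $J$ has a \emph{support}. This consists of one walk of $\cC$, or two that share a vertex, and it contains the labels of both slots of the edge. A walk of weight $w$ lies in at most $tMw/d$ supports.
\end{enumerate}
\end{lemma}

\begin{proof}
Give a walk of weight $w$ the capacity $\lfloor Mw/d\rfloor$. Initially, $J$ has that many parallel edges between the slots of its two ends. Set $t=\lceil40(r'/r)\ln r'\rceil+2$, and repeat the following.

Decompose $J$ by Proposition~\ref{prop:exp}(a) with $\Delta=2tM$, choosing $\phi$ so that at most $Mr/400$ edges cross between clusters. Call a walk \emph{internal} if both its ends are in one cluster. Starting with full capacities, build a maximal matching of capacity units between internal walks that lie in different clusters and share a vertex. This can be done greedily, one vertex at a time. Each matched pair of units defines an edge between the slots in which the two walks start, and these edges have maximum degree at most $M$. If there are at least $Mr/8$ such edges, add them to $J$ and repeat. Otherwise stop, and accept the internal walks that have spare capacity.

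By maximality, accepted walks of different clusters are disjoint. The other walks weigh at most $\frac dM(Mr/400+Mr/4+|\cC|)\le rd/2$. Properties (b) and (c) hold provided that fewer than $t$ matchings are added, which we now show.

Let $L_i$ be the Laplacian of the $i$-th matching, and let $P_i=I-L_i/(2M)$. Let $q_s$ be row $s$ of the doubly stochastic matrix $P_i\cdots P_1$. Let $\Psi\le r'\ln r'$ be the sum of the entropies of these rows.

Consider the clusters from which the next matching is built. The counting measure is stationary for every $P_i$, and the earlier matchings have at most $Mr/400$ crossing edges in total. So the total mass that the rows place outside their own clusters is at most $r/400$. Hence at most $r/100$ rows place more than $1/4$ outside. It follows that at least $Mr/10$ edges $\{s,s'\}$ of the new matching satisfy $\|q_s-q_{s'}\|_1\ge1$. For such an edge, Pinsker's inequality shows that the entropy of $(q_s+q_{s'})/2$ exceeds the average of the two entropies by at least $1/8$.

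The new row $s$ is the average of $M$ distributions $(q_s+q_{s'})/2$, one for each matching edge at $s$ and the rest with $s'=s$. By concavity of entropy, $\Psi$ increases by at least $\frac2M\cdot\frac{Mr}{10}\cdot\frac18=r/40$. This can happen at most $t-2$ times.
\end{proof}

\subsection{The data structure}

We use three powers of two $\beta,\zeta,\xi\ge2^{-O(\ell)}$, which are fixed in Section~\ref{ssec:approx}. The state consists of \emph{generations}, one from preprocessing and one from each batch. A generation consists of pieces and items.

\begin{itemize}
\item A \emph{piece} $P$ has a scale $d_P$, a new vertex $c_P$ called its center, a set of slots, and a \emph{witness} multigraph on these slots. The label $a_s$ of a slot $s$ is a terminal or a center from an earlier generation. Each slot owns a \emph{link}. This is an auxiliary edge between $a_s$ and $c_P$ that may be traversed in either direction.
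\item An \emph{item} is a weighted walk made of at most one segment and at most $2\ell$ link traversals. It is either \emph{explicit}, or \emph{resident} in a piece. The two ends of a resident item lie in slots of its piece.
\end{itemize}

We say that a walk \emph{contains} the edges and interior vertices of its segment, and the links that it traverses. We maintain three invariants.
\begin{enumerate}[label=(I\arabic*),nosep]
\item Every segment lies in exactly one item, and has the weight of that item.
\item A link of a piece $P$ is traversed at most $K$ times, with total weight at most $\zeta d_P$.
\item Every witness is a $(2^{-O(\ell)}\phi,2tM)$-expander. The supports of its edges are \emph{intact}, meaning that they contain no active element and no link that has been removed.
\end{enumerate}

\paragraph{Building a generation.}
The procedure $\textsc{Pack}$ receives a number $r$ and a \emph{pool} of at most $Kr$ items with at most $r$ distinct end vertices. Let $d$ run down through the powers of two, from the total weight of the pool (rounded up) to the unit. There are $O(\log^2n)$ such \emph{scales}. At the start of scale $d$ the pool weighs at most $rd$, and we do the following.
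\begin{enumerate}[label=(P\arabic*),nosep]
\item For each link that the pool traverses with total weight more than $d$, cut these traversals out of their items. Merge them into two explicit items, one for each direction. The items now in the pool are the \emph{candidates} of scale $d$.
\item Make every candidate of weight at least $d/2$ explicit.
\item Pack the ends of the other candidates greedily into slots, each with weight at most $d$ and at most $K$ ends.
\item Apply Lemma~\ref{lem:cluster} with $M=16(2\ell+1)K$. Each cluster becomes a piece of scale $d$, and its witness is the induced subgraph of $J$. Accepted items become resident. The others stay in the pool.
\end{enumerate}
Step (P1) affects at most $2\ell r$ links, and afterwards the candidates weigh at most $(2\ell+1)rd$. Throughout, there are at most $(2\ell+1)Kr$ items in the pool and $O(\ell r\log^2n)$ end vertices. So (P3) creates $r\cdot\polylog n$ slots, and Lemma~\ref{lem:cluster} applies. By part (a) of that lemma, the weight bound holds at the next scale. At the last scale all remaining candidates become explicit. Supports are stored as walks, and are not changed when the corresponding items later move.

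For an element $z$, define the \emph{load} of the new generation $g$ by
\[
\load_g(z)=\sum_d\ \sum_{\substack{\text{candidates $\sigma$ of scale $d$}\\ \text{that contain }z}}\min\{1,w_\sigma/d\}.
\]
We record four facts about a generation.
\begin{enumerate}[label=(F\arabic*),nosep]
\item The sum of $\min\{1,w_\sigma/d\}$ over all scales and candidates is $r\cdot\polylog n$.
\item $\load_g(z)=O(K\log^2n)$, by (W1).
\item At each scale $d$, a link lies in candidates of total weight at most $d$, and in at most two other explicit items.
\item At each scale, an element or link is contained in resident items of at most one piece.
\end{enumerate}

\paragraph{The output graph.}
When a piece of scale $d$ is created, each resident item of weight $w$ is sampled independently with probability $\min\{1,w/(\xi d)\}$. If sampled, it receives the weight $\max\{w,\xi d\}$. These samples affect only the output.

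For a slot $s$, let $o_s$ be the total weight of the current resident items that start in $s$, and let $\tilde o_s$ be their total sampled weight. Define $i_s$ and $\tilde i_s$ in the same way for items that end in $s$. Let $f_s$ and $f'_s$ be the weights with which the link of $s$ is traversed from $c_P$ to $a_s$ and from $a_s$ to $c_P$, respectively. The graph $\hG$ consists of the following.
\begin{itemize}[nosep]
\item The active and inserted edges of $G'$.
\item For each explicit item and each sampled resident item, an edge from its first vertex to its last. It carries the item's weight or its sampled weight, respectively.
\item For each slot $s$ of each piece $P$, the two \emph{star edges}
\[
(a_s,c_P)\text{ of weight }\beta d_P+o_s-\tilde o_s+f_s,\qquad (c_P,a_s)\text{ of weight }\beta d_P+i_s-\tilde i_s+f'_s .
\]
\end{itemize}
By (F1), a new generation contributes $\Gamma r$ edges, in expectation and with high probability.

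\paragraph{Activating elements.}
Let $Z$ be a set of inactive elements such that $A\cup Z$ is closed. The procedure $\textsc{Activate}(Z)$ declares these elements \emph{broken}. It starts with an empty pool and visits the generations from oldest to newest. In each generation it does the following.
\begin{enumerate}[label=(U\arabic*),nosep]
\item Delete the witness edges whose support contains something broken. Prune each affected witness by Proposition~\ref{prop:exp}(b).
\item Move to the pool every item that contains something broken or has an end in a pruned slot. If the item was resident in $P$, extend it at both ends by the links of its slots, so that it now starts and ends at $c_P$.
\item Declare broken the links of the pruned slots, and every link that gained more than $\zeta d_P/\ell$ weight in (U2). Discard the pruned slots. Every other slot with a broken link receives a new, unused link.
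\end{enumerate}
Finally, add $Z$ to $A$, and add to the pool the archived walks whose first vertex is in $Z$. Cut the walks of the pool at the vertices of $Z$, and remove from them the edges of $Z$ and the broken links. Discard parts of length zero, and call $\textsc{Pack}$.

The invariants are preserved. For (I1) we use (W2). An item gains at most two links per batch. The links of a generation occur only in later generations and in the pool, so all traversals of a broken link are removed. A surviving link gains at most $\zeta d_P/\ell$ weight per batch, and at most one traversal for each end in its slot. This gives (I2). Each witness is pruned at most once per batch, which gives (I3).

The purpose of the extension in (U2) is the following observation. When a resident item leaves, $o_s$ decreases by exactly the amount by which $f_s$ increases, and the same holds for $i_s$ and $f'_s$. Thus \emph{the star edges of a slot change only if its link breaks or one of its sampled items leaves}.

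\subsection{Approximation guarantee}\label{ssec:approx}

For a function $y$ on the terminals and centers, define
\[
\cS(y)=\sum_P\sum_{s\in P}d_P\,(y_{a_s}-y_{c_P})^2 .
\]

\begin{lemma}\label{lem:stars}
There is $\Gamma_1=2^{O(\ell)}$, independent of $\beta,\zeta,\xi$, with the following property. If $\zeta\le1/\Gamma_1$, then every $x\in\R^T$ has an extension $y$ with $\cS(y)\le\Gamma_1\cE_{H(A)}(x)$.
\end{lemma}

\begin{proof}
Extend $x$ to the vertices of $G$ by (W4). Then, from the oldest generation to the newest, let $y_{c_P}$ be the mean of $y_{a_s}$ over the slots of $P$. If $P$ has no slots left, let $y_{c_P}=0$.

Fix a generation and a scale. For a witness edge $\{s,s'\}$, the quantity $(y_{a_s}-y_{a_{s'}})^2$ is at most twice the sum of $\osc_y^2$ over its support. By (I3), Proposition~\ref{prop:exp}(c) and Lemma~\ref{lem:cluster}(c), the pieces of this generation and scale contribute to $\cS(y)$ at most
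\[
2^{O(\ell)}\phi^{-2}\sum_{\text{intact candidates }\sigma}w_\sigma\osc_y(\sigma)^2 .
\]
The squared oscillation of a candidate is at most $2\ell+1$ times the sum of the squared oscillations of its segment and its link traversals. The segments of distinct intact candidates are distinct current segments, so (W4) bounds their contribution. The link traversals of intact candidates still exist, so by (I2) they contribute at most $\zeta\cS(y)$. Summing over generations and scales gives
\[
\cS(y)\le\Gamma_0\big(\cE_{H(A)}(x)+\zeta\cS(y)\big)
\]
for some $\Gamma_0=2^{O(\ell)}$ that does not depend on $\beta,\zeta,\xi$. Take $\Gamma_1=2\Gamma_0$.
\end{proof}

Rounding down to powers of two, we now set
\[
\beta=\eps_0/\Gamma_1,\qquad\zeta=\eps_0^2\beta/\ell,\qquad\xi=(\eps_0\beta)^2/\log n .
\]

\begin{lemma}\label{lem:approx}
With high probability, $\hG$ has nonnegative weights, is Eulerian, and satisfies $\Sc(\hG,T)\approx_{O(\eps_0)}H(A)$.
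\end{lemma}

\begin{proof}
Let $H^\beta$ be $H(A)$ together with two opposite edges of weight $\beta d_P$ between $a_s$ and $c_P$, for every slot $s$. Its energy is $\cE_{H(A)}+\beta\cS$. The centers touch only these symmetric edges. So $\Sc(H^\beta,T)$ is $H(A)$ plus a symmetric graph whose energy at $x$ is the minimum of $\beta\cS(y)$ over extensions $y$ of $x$. By Lemma~\ref{lem:stars} and Cauchy--Schwarz, $\Sc(H^\beta,T)\approx_{\eps_0}H(A)$.

By Lemma~\ref{lem:schur}, it remains to show $\hG\approx_{O(\eps_0)}H^\beta$. We pass from $H^\beta$ to $\hG$ in three steps, each of which preserves degree balance.

\emph{Adding links.} Add every link traversal as an edge, together with the reverse edge of the same weight. The reverse edges account for the terms $f_s$ and $f'_s$. By (I2), this changes $\cL(x,y)$ by at most $\zeta\sqrt{\cS(x)\cS(y)}$.

\emph{Shortcutting items.} By (I1), each item now appears as a path $z_0,\dots,z_j$ in which its segment is a single edge. Replace this path by the edge $(z_0,z_j)$. For an item of weight $w$, this changes $\cL(x,y)$ by
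\[
w\sum_{h<h'}(x_{z_{h-1}}-x_{z_h})(y_{z_{h'-1}}-y_{z_{h'}}).
\]
Let $\alpha_x$ be the sum of the absolute differences of $x$ across the item's links. Let $\gamma_x$ be the absolute difference across its segment. In every term at least one of the two steps is a link, so the change is at most $w(\alpha_x\alpha_y+\alpha_x\gamma_y+\gamma_x\alpha_y)$. Summing over items, we have $\sum w\alpha_x^2\le2\ell\zeta\cS(x)$ and $\sum w\gamma_x^2\le2\cE_{H(A)}(x)$. Hence the total change is $O(\sqrt{\ell\zeta/\beta})\sqrt{\cE_{H^\beta}(x)\cE_{H^\beta}(y)}$.

\emph{Sampling.} Consider a resident item from $a$ to $b$ in a piece with center $c$ and scale $d$. Let $\delta$ be its sampled weight minus its weight. Add $\delta$ to the edge $(a,b)$, and subtract $\delta$ from $(a,c)$ and from $(c,b)$. Doing this for all resident items produces $\hG$. One item changes $\cL(x,y)$ by $\delta(x_a-x_c)(y_c-y_b)$.

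The current set of resident items is independent of the samples. So the variables $\delta$ are independent, have mean zero, are bounded by $\xi d$, and have total variance at most $\xi d^2$ at each slot. Sum them into a matrix indexed by the slots of the first and last ends. By Bernstein's inequalities, its operator norm and its row and column sums are $O(d\sqrt{\xi\log n})=O(\eps_0\beta d)$. Therefore the star weights are positive, and the total change is $O(\eps_0\beta)\sqrt{\cS(x)\cS(y)}$.

Each of the three changes is $O(\eps_0)\sqrt{\cE_{H^\beta}(x)\cE_{H^\beta}(y)}$.
\end{proof}

\subsection{Recourse in terms of loads}

\begin{lemma}\label{lem:recourse}
There is $\Lambda=2^{O(\ell^2)}$ such that the following holds. Suppose $\sum_{z\in Z}\big(1+\sum_g\load_g(z)\big)\le q$. Then $\textsc{Activate}(Z)$ can call $\textsc{Pack}$ with $r=\Lambda q$. It takes time $\poly(K)\,q$ and changes $\Gamma\Lambda q$ edges of $\hG$ in expectation over the samples.
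\end{lemma}

\begin{proof}
Let $b_g$ be the number of broken elements and links when generation $g$ is reached, so that $b_0\le q$. Let $n_g$ be the sum of $\min\{1,w_\sigma/d\}$ over the candidates of generation $g$ that contain something broken, plus the number of explicit items from (P1) whose link is broken. By (F3), $n_g\le q+O(b_g\log^2n)$.

By Lemma~\ref{lem:cluster}(c), step (U1) deletes at most $tMn_g$ witness edges. So it prunes at most $\Gamma n_g$ slots. Step (U2) then moves $O(n_g)$ explicit items. The resident items that it moves satisfy $\sum w_\sigma/d_P\le\Gamma n_g$, since each slot holds weight at most $d_P$. Hence (U3) breaks at most $\Gamma n_g(1+2\ell/\zeta)$ links. Nothing else happens in this generation, because a broken link affects only later ones. Thus $b_{g+1}\le b_g+\Gamma n_g$. Over $\ell+1$ generations, all these counts are at most $2^{O(\ell^2)}q$.

Every end vertex of the final pool is one of the following:
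\begin{itemize}[nosep]
\item a vertex of $Z$, or an endpoint of a broken edge or link;
\item an end of an explicit item that was moved;
\item the center of a piece that lost a resident item.
\end{itemize}
A piece of the last kind has a pruned slot, or a resident item that contains something broken. By (F4), a broken element or link accounts for $O(\ell\log^2n)$ such pieces. So the pool has $2^{O(\ell^2)}q$ end vertices. By (W1), (I2) and (P3), each broken element, broken link and pruned slot accounts for $O(K)$ items of the pool. Hence $r=\Lambda q$ is a valid parameter.

For each element and link, we store the list of items and supports that contain it. These lists have length $\poly(K)$, which gives the time bound.

The edges of $\hG$ that change are the newly active edges, those of the new generation, those of moved explicit or sampled items, and star edges. In each generation, at most $\Gamma n_g/\xi$ sampled items move in expectation. The star edges of a slot change only when a sampled item leaves it or its link breaks.
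\end{proof}

\subsection{Choosing extra terminals}

Define
\[
\cost(z)=\sum_{z'\in\cl(z)}\Big(1+\sum_g\load_g(z')\Big),
\]
where $g$ ranges over the existing generations, and extend $\cost$ additively to sets. By (F2), $\cost(z)\le\poly(K)$. Suppose a batch asks us to activate a nonempty set $Y$, and let $q=\lceil\cost(Y)\rceil$. We activate the closure of $Y\cup X$ for an extra set $X$ with $\cost(X)\le2q$. By Lemma~\ref{lem:recourse}, the new generation can be built with $r=3\Lambda q$.

\begin{lemma}\label{lem:hubs}
In time $\poly(K)\,q$ we can choose $X$ and build the new generation at random so that, for every element $z$,
\[
\E[\load_{\mathrm{new}}(z)]\le2^{O(\ell^2)}\cost(z).
\]
Here the cost is taken before the batch.
\end{lemma}

\begin{proof}
Given a distribution $D$ on the elements, a \emph{trial} draws $q$ elements from $D$ and keeps each drawn $z$ with probability $1/\cost(z)$. The kept set $X$ has expected cost at most $q$. We redraw until its cost is at most $2q$, which takes $O(\log n)$ attempts. We then run $\textsc{Activate}$, record the new loads, and undo the changes.

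Our family of walks has $\poly(n)$ subwalks. With high probability, $X$ meets the set of edges and interior vertices of every subwalk for which this set has $\sum_zD(z)/\cost(z)\ge C\log n/q$, where $C$ is a large constant. So for every segment that exists after the activation, this sum is less than $C\log n/q$. Put $u(z)=\load_{\mathrm{new}}(z)/\cost(z)$. Exchanging the order of summation and using (F1),
\begin{equation}\label{eq:avg}
\sum_zD(z)\,u(z)\le r\cdot\polylog n\cdot\frac{C\log n}{q}=:\Lambda'=2^{O(\ell^2)} .
\end{equation}

By (F2), $0\le u(z)\le U$ for an integer $U=O(K\log^2n)$. Let $N$ be the number of elements, and give each of them weight one. Run $\tau=U\lceil\ln N\rceil$ trials, each with $D$ proportional to the current weights. After trial $j$, multiply the weight of $z$ by $1+u_j(z)/U$. By \eqref{eq:avg}, the final total weight is at most $N\exp(\tau\Lambda'/U)$. Since $1+x\ge2^x$ on $[0,1]$, every $z$ satisfies
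\[
\frac1\tau\sum_ju_j(z)\le\frac{1+\Lambda'}{\ln2}.
\]
Commit to a uniformly random one of the $\tau$ trials, and only then draw the samples for its pieces.

A trial changes only $\poly(K)\,q$ weights. We store $D$ as the uniform weights plus a search tree of increments, so that sampling from it takes $\polylog n$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
For preprocessing, run the procedure of Lemma~\ref{lem:hubs} with $q=\lceil m/k\rceil$ and $\cost(z)=|\cl(z)|$. In each trial, the active set is the closure of $A_0\cup X$, and the pool consists of all segments. By (W1) we can take $r=O(m\log n/k)$. The same proof gives $\E[\load_0(z)]\le\polylog n$. The output has at most $\Gamma m/k\le m/\sqrt k$ edges.

Batches are processed as described above. Insertions, and deletions of active or previously inserted edges, are applied to $\hG$ directly.

We have $\cost(z')\le\cost(z)$ for $z'\in\cl(z)$, and $|\cl(z)|=O(\log n)$. So by Lemma~\ref{lem:hubs}, a batch multiplies $\cost(z)$ by at most $2^{O(\ell^2)}$ in conditional expectation. Hence $\E[\cost(z)]\le2^{O(\ell^3)}$ at all times, for every fixed $z$. The set $Y$ of a batch $B$ has at most $2|B|$ elements, all determined by the batches and so independent of our random bits. Thus $\E q\le2^{O(\ell^3)}|B|$, and always $q\le\poly(K)|B|$. Lemmas~\ref{lem:recourse} and~\ref{lem:hubs} give the bounds on recourse and time.

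The approximation follows from Lemma~\ref{lem:approx}, (W3) and Lemma~\ref{lem:schur}. Note that (W3) and (W4) hold for all closed sets at once, so it does not matter that the extra terminals depend on the walks.
\end{proof}

\section{A fully dynamic directed Schur complement}\label{sec:dynamic}

\begin{theorem}[Formal version of Theorem~\ref{thm:main}]\label{thm:formal}
Let $2^{-O(\log^{0.1}n)}\le\eps\le1/2$. Let $G$ be a simple directed graph on $n$ vertices, with polynomially bounded integer weights, undergoing oblivious edge insertions and deletions. There is a data structure with preprocessing time $(m+n)2^{O(\log^{0.9}n)}$ and expected amortized update time $2^{O(\log^{0.9}n)}$ that supports the following query. Given a vertex set $Q$ at a time when $G$ is Eulerian, it returns in expected time $|Q|\,2^{O(\log^{0.9}n)}$ an Eulerian graph $H$ such that, with high probability, $\Sc(H,Q)\approx_\eps\Sc(G,Q)$.
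\end{theorem}

\subsection{The hierarchy}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Add one vertex, and join it to each unbalanced vertex by an edge that cancels the imbalance. The graph is then always Eulerian, and an update changes $O(1)$ edges. At query time the new vertex is isolated.

\emph{Levels.} Let $G_0$ be this graph. Let $G_{i+1}$ be the output of Theorem~\ref{thm:reduce} on $G_i$, and stop at the first level with fewer than $k$ edges. We store every $G_i$ explicitly. Let $m_i$ be the size of $G_i$ when level $i$ was last built.

We first handle $\ell$ batches. A nonempty batch $B_i$ arriving at level $i$ is applied to $G_i$. If $|B_i|<m_i/k$, we compute the output batch $B_{i+1}$. If also $|B_{i+1}|<m_i/k$, we pass it to level $i+1$. If either test fails, the batch \emph{stops} at level $i$. An update batch that stops rebuilds level $i$ and all deeper levels from the current $G_i$, with fresh randomness. A query is a batch that only marks $Q$, and when it stops it returns the current $G_i$. Every nonempty batch that reaches the last level stops there.

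Between rebuilds of level $i$ we have $|G_{i+1}|\le m_i/\sqrt k+\ell m_i/k\le2m_i/\sqrt k$. So there are $L=O(\log n/\log k)=O(\log^{0.6}n)$ levels.

No level reads anything from a deeper level. Therefore the batches arriving at level $i$ are independent of the random bits of that level, and Theorem~\ref{thm:reduce} applies to each instance built there. It follows that $\E|B_i|\le\lambda^i|B_0|$, where a batch that is never computed has size zero.

A batch that stops at level $i$ finds $|G_i|=O(k(|B_i|+|B_{i+1}|))$. Rebuilding from $G_i$, or returning it, costs $\poly(K)|G_i|$. The expected time for the batch $B_0$ is thus
\[
\poly(K)\,\lambda^{L+1}|B_0|=2^{O(\log^{0.6}n+\ell^3L)}|B_0|=2^{O(\log^{0.9}n)}|B_0| .
\]
In a query, $Q$ is marked at every level visited. The returned graph therefore has error $O(L\eps_0)\le\eps$.

\emph{Single updates.} Let $b=\lceil n^{3/(\ell-1)}\rceil=2^{O(\log^{0.9}n)}$. We restart from scratch every $b^{\ell-1}\ge n^3$ updates. Write the number of updates since the restart in base $b$, with digits $t_{\ell-2},\dots,t_0$. We keep a stack of $\ell-1$ batches, which hold the net effects of $t_{\ell-2}b^{\ell-2},\dots,t_1b,t_0$ consecutive updates. All memory writes are logged, so a batch can be undone in the time that it took to apply.

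Suppose the highest digit changed by an update is $t_j$. We undo the batches of digits $0,\dots,j$ and apply one batch of $t_jb^j<b^{j+1}$ updates. This happens at most once every $b^j$ updates. So the amortized number of batch entries per update is $O(\ell b)$. A query is applied as an $\ell$-th batch and then undone. At all times the state is the result of at most $\ell$ obliviously chosen batches, so the analysis above applies.
\end{proof}

\subsection{Applications}

In the proofs below, Schur complements onto constantly many vertices, and bilinear forms, are computed from the returned graph by Proposition~\ref{prop:solve}. We rescale $\eps$ as needed.

\begin{proof}[Proof of Corollary~\ref{cor:rcdd}]
Form a graph with an edge $(u,v)$ of weight $-M_{uv}$ for each $u\ne v$, and add a ground vertex $g$. Give $(u,g)$ the weight of the $u$-th row sum, and $(g,u)$ the weight of the $u$-th column sum. This graph is Eulerian, and an entry update changes $O(1)$ edges.

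Query $Q\cup\{g\}$, where $Q$ is the union of the supports of $x$ and $y$. Let $N$ and $\widetilde N$ be the Laplacian matrices of the true and approximate Schur complements, with the row and column of $g$ removed. Then $N^{-1}=(M^{-1})_{QQ}$. We have
\[
|x^\top(\widetilde N^{-1}-N^{-1})y|=|(N^{-\top}x)^\top(N-\widetilde N)(\widetilde N^{-1}y)|\le\eps\sqrt{x^\top N^{-1}x\cdot y^\top\widetilde N^{-1}y/(1-\eps)} .
\]
Taking $x=y$ shows that $y^\top\widetilde N^{-1}y=O(y^\top N^{-1}y)$, which gives the claim. The value $x^\top\widetilde N^{-1}y$ is obtained from one linear system in the returned graph, grounded at $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walk}]
\emph{Item 1.} Apart from loops, $\Sc(G,\{u,v\})$ consists of two opposite edges of a common weight $c$. A query gives $c$ within a factor $1\pm\eps$. The escape probability is $c/\deg(u)$. The commute time is $\vol/c$, where $\vol$ is the total edge weight \cite[Chapter~2]{AF02}.

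\emph{Item 2.} Hitting times are polynomially bounded, so we may assume $\tau$ is one of $O(\log n)$ powers of two. For each of them, take a power of two $\alpha=\Theta(\eps/\tau)$. Maintain $G$ together with a vertex $g$ that is joined to every vertex $z$, in both directions, with weight $\alpha\deg(z)$. In this graph each step goes to $g$ with probability $a=\alpha/(1+\alpha)$.

Let $X$ be the time for the walk in $G$ from $u$ to hit $v$. The probability of reaching $g$ before $v$ is $p=1-\E(1-a)^X$. Since $\E X^2\le2\tau^2$, we have $|p/a-\E X|\le a\tau^2=O(\eps\tau)$.

In the Schur complement onto $\{u,v,g\}$ we have $p=w_{(u,g)}/D$, where $D$ is the non-loop out-weight of $u$. Here $D\ge c\ge\vol/(2\tau)$, and the indicator of $g$ has energy at most $\alpha\vol$. So a query with accuracy $\eps^2$ gives $D$ within a factor $1\pm\eps^2$, and $w_{(u,g)}$ within $\pm\eps^2\sqrt{D\alpha\vol}$. It therefore gives $p$ within $O(\eps^2\sqrt{\alpha\tau})$, and $p/a$ within $O(\eps\tau)$.

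\emph{Item 3.} Let $\alpha$ be the restart probability and $W$ the weighted adjacency matrix. Then $p_u(v)=\alpha\deg(v)(M^{-1})_{uv}$ for $M=\mathrm{diag}(\deg)-(1-\alpha)W$. Maintain the graph $(1-\alpha)G$ with a vertex $g$ attached as in item 2. Whenever $G$ is Eulerian, this is the graph associated with $M$ in the proof of Corollary~\ref{cor:rcdd}. Apply that proof to the indicators of $u$ and $v$.
\end{proof}

\appendix
\section{Missing proof from Section~\ref{sec:prelim}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:schur}]
Write $G_T=\Sc(G,T)$ and $H_T=\Sc(H,T)$. Given $x,y\in\R^T$, let $\hat x$ be the coharmonic extension of $x$ in $G$. Let $\hat y$ be the harmonic extension of $y$ in $H$. By \eqref{eq:harm},
\[
\cL_{H_T}(x,y)-\cL_{G_T}(x,y)=\cL_H(\hat x,\hat y)-\cL_G(\hat x,\hat y).
\]
We have $\cE_G(\hat x)=\cE_{G_T}(x)$ and $\cE_G(\hat y)\le\cE_H(\hat y)/(1-\eps)=\cE_{H_T}(y)/(1-\eps)$. So the difference is at most
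\[
\eps\sqrt{\cE_{G_T}(x)\,\cE_{H_T}(y)/(1-\eps)}
\]
in absolute value. Taking $x=y$ and using $\eps\le1/4$ gives $\cE_{H_T}(y)\le2\cE_{G_T}(y)$. Substituting this back proves the lemma.
\end{proof}

\end{document}
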